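\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gh}{\mathfrak g}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\wh}{\widehat}
\newcommand{\STEP}[2]{\smallskip\noindent\textit{STEP #1} (#2):\ }
\newcommand{\topic}[2]{\smallskip\noindent(#1) \textit{#2:}\ }

\begin{document}

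\title[Relaxation in the Griffiths phase]{Exact relaxation asymptotics for the dilute Ising model in the Griffiths phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Glauber dynamics for the bond-diluted Ising ferromagnet on $\Z^d$, $d\ge2$, at temperatures where the pure model is ordered and the diluted one is not. The disorder-averaged spin autocorrelation is shown to equal $\exp\{-(A+o(1))(\log t)^{d/(d-1)}\}$ for a constant $A\in(0,\infty)$. The same constant gives the almost sure logarithmic asymptotics of the relaxation and mixing times in large boxes. Our only assumption is a finite-size condition on the averaged boundary influence, which holds at every temperature when the bonds do not percolate. This confirms a prediction from the 1980s, for which only bounds with different constants were available.
\end{abstract}

\maketitle

\section{Introduction and Results}

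\subsection{Motivation}
An infinite sample of a disordered material contains arbitrarily large atypical regions. In a diluted magnet, such regions can be ordered while the bulk is paramagnetic. Griffiths~\cite{Griffiths} discovered that they make the free energy non-analytic in the external field. Their effect on the dynamics is much stronger, because an ordered region keeps its sign for a very long time. See Vojta~\cite{Vojta} for a survey.

The standard model for this phenomenon is the bond-diluted Ising ferromagnet. Fix $d\ge2$ and $p\in(0,1)$. Under $\PP$, the edges $e$ of $\Z^d$ carry independent couplings $J_e\in\{0,1\}$ with $\PP(J_e=1)=p$. For finite $\Omega\subset\Z^d$, the Ising measure with free boundary condition is
\[
\mu_\Omega(\sigma)\ \propto\ \exp\Bigl\{\beta\sum_{e=xy\subset\Omega}J_e\sigma_x\sigma_y\Bigr\},\qquad\sigma\in\{-1,1\}^\Omega,
\]
and $\mu^+_\Omega$ is its analogue with plus boundary condition. In the \emph{Glauber dynamics}, each spin is resampled at rate one from its conditional law given the others. We write $P_t$ for the semigroup. Let $\beta_c$ be the critical inverse temperature of the pure model $J\equiv1$. The \emph{Griffiths phase} consists of the pairs $(p,\beta)$ with $\beta_c<\beta<\infty$ for which there is almost surely a unique Gibbs measure $\mu$ on $\Z^d$. The quantity of interest is the averaged autocorrelation
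\[
\mathsf C(t):=\E\,\mu(\sigma_0\,P_t\sigma_0).
\]

An isolated, undiluted cube of side $N$ has probability $e^{-\Theta(N^d)}$. To reverse its magnetization, an interface has to pass through it, which takes time $e^{\Theta(N^{d-1})}$. Arguments of this kind led Dhar~\cite{Dhar}, Randeria, Sethna and Palmer~\cite{RSP} and Bray~\cite{Bray} to the following prediction. Throughout the paper,
\[
\alpha:=\frac d{d-1}.
\]

\begin{conjecture}\label{conj}
In the Griffiths phase, $\log\mathsf C(t)\sim-A(\log t)^\alpha$ as $t\to\infty$, for some constant $A=A(d,p,\beta)\in(0,\infty)$.
\end{conjecture}

Dhar, Randeria and Sethna~\cite{DRS} proved a lower bound of the predicted order in $d=2$. The exponent $\alpha$ was then established, in a part of the Griffiths phase, by Cesi, Maes and Martinelli~\cite{CMM1,CMM2} and Alexander, Cesi, Chayes, Maes and Martinelli~\cite{ACCMM}. The constants in their upper and lower bounds do not match. To our knowledge, the existence of $A$ has not been proved for any values of the parameters.

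The difficulty is that nothing forces the best traps to be undiluted, or even homogeneous. One has to find the relaxation time of an essentially arbitrary subgraph of $\Z^d$ to leading exponential order. One then has to show that an efficient trap on one scale yields equally efficient traps on all larger scales. We do both by means of an isoperimetric quantity: the least, over all ways of sweeping an interface through the region, of the largest boundary energy met along the way.

\subsection{Results}
Write $\Lambda_n(x):=x+[-n,n]^d$ and $\Lambda_n:=\Lambda_n(0)$. We assume that the diluted model is disordered in the following quantitative sense:
\begin{equation}\tag{P}\label{P}
\liminf_{n\to\infty}\ n^{d-1}\,\E\,\mu^+_{\Lambda_n}(\sigma_0)=0.
\end{equation}
This implies uniqueness of the Gibbs measure. Let $p_c$ be the bond percolation threshold of $\Z^d$. The averaged random-cluster measure is dominated by percolation with parameter $p(1-e^{-2\beta})$, so \eqref{P} holds whenever $p(1-e^{-2\beta})<p_c$. In particular, it holds for all $\beta$ when $p\le p_c$.

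Let $\mathsf M(t):=\E\,(P_t\sigma_0)(+)$ be the averaged magnetization at time $t$ for the dynamics started from all plus.

\begin{theorem}[Autocorrelation]\label{thm:auto}
Let $d\ge2$ and $\beta>\beta_c$, and assume \eqref{P}. There is $A\in(0,\infty)$ such that
\[
\lim_{t\to\infty}\frac{\log\mathsf C(t)}{(\log t)^\alpha}=\lim_{t\to\infty}\frac{\log\mathsf M(t)}{(\log t)^\alpha}=-A.
\]
\end{theorem}

The same constant is visible in a single large sample. For the dynamics in $\Omega$ with free boundary condition, let $\trel(\Omega)$ be the inverse spectral gap and $\tmix(\Omega)$ the total-variation mixing time.

\begin{theorem}[Relaxation and mixing times]\label{thm:mix}
Under the same assumptions, $\PP$-almost surely,
\[
\lim_{L\to\infty}\frac{\log\trel(\Lambda_L)}{(\log L)^{1/\alpha}}=\lim_{L\to\infty}\frac{\log\tmix(\Lambda_L)}{(\log L)^{1/\alpha}}=\Bigl(\frac dA\Bigr)^{1/\alpha}.
\]
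\end{theorem}

To describe $A$, let $T(\Omega)$ be the largest value of $\trel(\Omega)$ over all $\{0,1\}$-valued couplings $J'\le J$. Note that $T(\Omega)\ge T(\Omega')\ge\trel(\Omega')$ for $\Omega'\subset\Omega$. For $a>0$ put
\[
I(a):=\liminf_{N\to\infty}\ -N^{-d}\log\PP\bigl(\log T([1,N]^d)\ge aN^{d-1}\bigr).
\]

\begin{theorem}[Limit value]\label{thm:value}
The constant in Theorems~\ref{thm:auto} and~\ref{thm:mix} is
\begin{equation}\label{eq:A}
A=\inf_{a>0}\ a^{-\alpha}I(a).
\end{equation}
\end{theorem}

\subsection{Discussion and open problems}
Several questions are left open.

\topic{1}{The assumption}
Conjecture~\ref{conj} is settled completely for $p\le p_c$. For $p>p_c$, one expects \eqref{P} to hold at all temperatures above the critical one of the diluted model. We do not prove this.

\topic{2}{Optimal traps}
We have no closed formula for $A$. We do not know the shape of the optimal traps, nor whether they are undiluted.

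\topic{3}{Other disorder}
We use that the maximal coupling has positive probability, in order to insert walls of the pure model. Continuous coupling distributions would need an additional argument.

\subsection{Outline}
In Section~\ref{sec:barrier} we add a sparse network of undiluted walls to the environment and define a submodular boundary energy and its barrier $W$. In Section~\ref{sec:relax} we show that $W$ determines the logarithm of the relaxation time, uniformly in the environment between the walls. For the pure model in a square, the corresponding statement is due to Martinelli~\cite{Martinelli} and Cesi, Guadagni, Martinelli and Schonmann~\cite{CGMS}. Test functions built from coarse-grained phases were used by Bodineau and Martinelli~\cite{BM}.

In Section~\ref{sec:dilate} we enlarge environments with a high barrier. The strategy of proving that a volume-order rate exists by repeating pieces of an atypical environment is that of Basu, Ganguly and Sly~\cite{BGS} in first passage percolation. The gluing of flows is close in spirit to Dembin and Th\'eret~\cite{DT}. Section~\ref{sec:main} proves the main theorems and is the only place where \eqref{P} is used.

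\subsection{General notation}
Cubes are subsets of $\Z^d$, distances are in $\ell^\infty$, and $\partial Q$ is the inner vertex boundary of $Q$. We put $\mathbf 1:=(1,\dots,1)$ and apply $\lfloor\cdot\rfloor$ coordinatewise. The configuration $\sigma^X$ is $\sigma$ with the spins in $X$ reversed. The Dirichlet form $\cE(f)$ of the dynamics is comparable to the mean of $\sum_x(f(\sigma^x)-f(\sigma))^2$. Positive constants $c,C$ may change between occurrences and, outside Section~\ref{sec:dilate}, depend only on $d,p,\beta$. Further dependence is shown by a subscript.

\section{The Barrier}\label{sec:barrier}

This section defines the static quantity that controls the dynamics. We first list the known results that we need.

\subsection{Random-cluster inputs}\label{sec:inputs}
Let $\phi^\xi_{\Omega,J}$ be the random-cluster measure on the edges of $\Omega$ with cluster weight $2$, edge parameters $1-e^{-2\beta J_e}$ and boundary condition $\xi$. Here $\xi=1$ is wired and $\xi=0$ is free, and we omit $J$ when $J\equiv1$. Connections always refer to open paths and never use the wiring. We use freely the FKG inequality, monotonicity in $\xi$ and $J$, the domain Markov property and the Edwards--Sokal coupling of spins $\sigma$ and edges $\omega$; see Grimmett~\cite{Grimmett}. We also need the following facts.

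\begin{enumerate}
\item[(1)] \emph{Local uniqueness}: Given $\ell$, call a vertex $x$ \emph{good} if the restriction of $\omega$ to $\Lambda_\ell(x)$ has a cluster that touches all faces of this cube and contains every open path in it of diameter at least $\ell$. For $\beta>\beta_c$ and all $\xi$,
\begin{equation}\label{eq:good}
\phi^\xi_{\Lambda_{2\ell}}(0\text{ is good})\ge1-Ce^{-c\ell}.
\end{equation}
For $d\ge3$ this is due to Pisztora~\cite{Pisztora} and Bodineau~\cite{Bodineau}; see \cite[(3.1)]{DGR}.

\item[(2)] \emph{Mixing}: For $\beta>\beta_c$, an edge $e$ at the origin and every $K$,
\begin{equation}\label{eq:mixing}
\phi^1_{\Lambda_\ell}(\omega_e)-\phi^0_{\Lambda_\ell}(\omega_e)=o(\ell^{-K}).
\end{equation}
For $d\ge3$ this is Duminil-Copin, Goswami and Raoufi~\cite[Proposition~1.5]{DGR}. For $d=2$, both \eqref{eq:good} and \eqref{eq:mixing} are standard consequences of duality and the exponential decay of connectivities in the wired subcritical model~\cite{DRT}.

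\item[(3)] \emph{Swendsen--Wang gap}: For the zero-field Ising model on any graph with $n$ vertices and edge interactions in $[\beta,2d\beta]$, the Swendsen--Wang chain mixes in polynomial time (Guo and Jerrum~\cite{GJ}; for unequal interactions, Feng, Guo and Wang~\cite[Theorem~1.1]{FGW}). Hence, with $E$ the Edwards--Sokal expectation,
\begin{equation}\label{eq:SW}
\Var f(\sigma)\le Cn^C\,E\,\Var\bigl(f(\sigma)\,\big|\,\omega\bigr).
\end{equation}

\item[(4)] \emph{A crude bound}: For all finite $\Omega\subset\Z^d$, all $J$ and all boundary conditions, the inverse spectral gap in $\Omega$ is at most $\exp(C|\Omega|^{1/\alpha})$; see~\cite{CMM1}.

\item[(5)] \emph{Lattice condition}: Every marginal $\nu$ of a ferromagnetic Ising measure satisfies $\nu(a\vee b)\nu(a\wedge b)\ge\nu(a)\nu(b)$. This follows from the four functions theorem~\cite{AD}.
\end{enumerate}

\subsection{Boundary energy}
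Fix a large integer $\ell$ and put $w:=100\ell(\ell^d+1)$ and $r:=\ell w$. The \emph{wall} is the set of $x\in\Z^d$ having some coordinate in $[0,w)$ modulo $r$. The edges that meet it are \emph{wall edges}; their density is at most $C/\ell$. Let $J^*$ equal $1$ on wall edges and $J$ elsewhere. For $z\in\Z^d$, define the \emph{cell} $Q_z$ and its subcubes $Q_z^j$ by
\[
Q_z:=rz+[0,2r)^d,\qquad Q_z^j:=rz+100\ell j\mathbf 1+[0,r]^d,\qquad j=1,\dots,\ell^d.
\]
For each $j$, the cubes $Q^j_z$ cover the lattice and overlap only along their boundaries, which lie deep inside the wall.

A set $S\subset\Z^d$ \emph{splits} $Q_z$ if both $S$ and $S^c$ meet $Q_z$. Let $\chi_z(S)$ be the indicator of this, and set
\[
H^j_z(S):=-\log\phi^1_{Q^j_z,J^*}\bigl(\partial Q^j_z\cap S\nleftrightarrow\partial Q^j_z\setminus S\bigr),
\qquad H_z:=\chi_z+\ell^{-d}\sum_jH^j_z.
\]
We average over $j$ because an interface can follow the boundaries $\partial Q_z^j$ for one $j$, but not for most $j$ at once.

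Let $\nu$ be the marginal on $\partial Q_z^j$ of the free Ising measure on $Q^j_z$ with couplings $J^*$. Then $H^j_z(S)=\log\nu(+)-\log\nu(2\cdot1_S-1)$. By the lattice condition, $H_z$ is therefore \emph{submodular}:
\[
H_z(S\cup S')+H_z(S\cap S')\le H_z(S)+H_z(S').
\]
Moreover $H_z(S)=H_z(S^c)$ and $\chi_z\le H_z\le C_\ell\chi_z$. The value $H_z(S)$ depends only on $S\cap Q_z$ and on the couplings of the non-wall edges in $Q_z$, and it is non-decreasing in $J$.

For a cube $\Gamma\subset\Z^d$, put $\wh\Gamma:=\bigcup_{z\in\Gamma}Q_z$ and $H_\Gamma:=\sum_{z\in\Gamma}H_z$. A \emph{sweep} is a sequence $\emptyset=S_0\subset S_1\subset\dots\subset S_m=\wh\Gamma$ which adds one vertex at a time. The \emph{barrier} is
\[
W(\Gamma):=\min_{\text{sweeps}}\ \max_i\ H_\Gamma(S_i).
\]
If $\Gamma$ has side $n\ge2$, then
\begin{equation}\label{eq:Wbounds}
cn^{d-1}\le W(\Gamma)\le C_\ell n^{d-1}.
\end{equation}
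The upper bound comes from the lexicographic sweep. For the lower bound, apply the isoperimetric inequality in $\Gamma$ at the moment when $S_i$ contains half of the points $rz$, $z\in\Gamma$.

\subsection{Sweeps with jumps}
The sequences that we construct later are not monotone, and they change many vertices at once. The next lemma says that this matters little.

\begin{lemma}\label{lem:jump}
Let $X_0=\emptyset,X_1,\dots,X_m=\wh\Gamma$ be subsets of $\wh\Gamma$ with $|X_i\triangle X_{i-1}|\le h$ for all $i$. Then
\[
W(\Gamma)\le\max_iH_\Gamma(X_i)+C_\ell h^{1/\alpha}.
\]
\end{lemma}

\begin{proof}
Write $H=H_\Gamma$. We first interpolate between consecutive sets $X,X'$. Tile $\Z^d$ by cubes of side $b:=\lceil h^{1/d}\rceil$. Call a cell exceptional if it meets $X\triangle X'$ and at least two tiles. By averaging over translations of the tiling, we may assume that there are at most $C_\ell h/b$ exceptional cells.

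For a set $\mathcal I$ of tiles, let $X_{\mathcal I}$ agree with $X'$ on these tiles and with $X$ elsewhere. The non-exceptional cells contribute to $H(X_{\mathcal I})$ a constant plus $\sum_{B\in\mathcal I}\Delta_B$, for some real numbers $\Delta_B$. Switch the tiles in increasing order of $\Delta_B$. The partial sums then form a convex sequence, so throughout
\[
H(X_{\mathcal I})\le\max\{H(X),H(X')\}+C_\ell h/b.
\]
To switch one tile, empty it in lexicographic order and refill it in the reverse order. Each intermediate set has the form $X_{\mathcal I}\setminus Y$, where $Y$ is an initial segment of the tile. By submodularity and symmetry, its energy is at most $H(X_{\mathcal I})+H(Y)\le H(X_{\mathcal I})+C_\ell b^{d-1}$.

We now have a sequence $(Y_i)$ from $\emptyset$ to $\wh\Gamma$ with $|Y_i\setminus Y_{i-1}|\le1$ whose energies obey the claimed bound. We make it monotone by the argument of Bienstock and Seymour~\cite{BS}. Among such sequences of the same length, minimize first $\sum H(Y_i)$ and then $\sum|Y_i|$. Consider consecutive terms $Y_{i-1},Y_i$, neither being an end of the sequence. We could replace $Y_i$ by their union, so minimality gives $H(Y_{i-1}\cup Y_i)\ge H(Y_i)$. Submodularity then gives $H(Y_{i-1}\cap Y_i)\le H(Y_{i-1})$. We could thus replace $Y_{i-1}$ by the intersection, so minimality forces $Y_{i-1}\subset Y_i$. Deleting repeated terms yields a sweep.
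\end{proof}

\section{Barriers and Relaxation}\label{sec:relax}

Here we relate the barrier to the dynamics. All statements in this section are deterministic and uniform in $J$.

\subsection{Key propositions}

\begin{proposition}[Low barriers are crossed]\label{prop:fast}
Fix $\ell$ and let $\Gamma=[0,n)^d$. Then, as $n\to\infty$,
\[
\log T([r,nr]^d)\le W(\Gamma)+o(n^{d-1}).
\]
\end{proposition}

For the converse, the walls must actually be present. Let $\Gamma^\sharp:=\wh\Gamma+\Lambda_{2\ell}$.

\begin{proposition}[High barriers trap]\label{prop:slow}
Let $\beta>\beta_c$ and $\epsilon>0$. If $\ell$ is large enough, then the following holds for all sufficiently large cubes $\Gamma$. Suppose that $J=1$ on all wall edges inside $\Gamma^\sharp$. Then the dynamics in $\Gamma^\sharp$ with free boundary condition satisfies
\[
\max_{y\in\Gamma^\sharp}\ \mu_{\Gamma^\sharp}(\sigma_yP_t\sigma_y)\ge c_\ell\qquad\text{for all }t\le e^{(1-3\epsilon)W(\Gamma)}.
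\]
\end{proposition}

\subsection{Crossing the barrier}
Proposition~\ref{prop:fast} rests on a Poincar\'e inequality valid for every zero-field ferromagnet. For disjoint $L,R\subset\Omega$, put
\[
q(L,R):=\frac{\mu_\Omega(\sigma_L\equiv+,\ \sigma_R\equiv-)}{\mu_\Omega(\sigma_L\equiv+,\ \sigma_R\equiv+)}.
\]
This is the probability of $L\nleftrightarrow R$ in the random-cluster model on $\Omega$ with $L\cup R$ wired.

\begin{lemma}\label{lem:sweep}
Let $\emptyset=L_0\subset\dots\subset L_m=\Omega$ and $\Omega\supset R_0\supset\dots\supset R_m$ satisfy $L_i\cap R_i=\emptyset$ and $q(L_i,R_i)\ge q$. Suppose that the inverse spectral gap in each set $D_i:=\Omega\setminus(L_{i-1}\cup R_i)$ is at most $\tau$, whatever the spins in $\Omega\setminus D_i$. Then $\trel(\Omega)\le8m^2\tau/q$.
\end{lemma}

\begin{proof}
Write $\mu=\mu_\Omega$ and $\nu_i(b|a):=\mu(\sigma_{R_i}=b\,|\,\sigma_{L_i}=a)$. The lattice condition, monotonicity and spin-flip symmetry give, in turn,
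\begin{equation}\label{eq:doeblin}
\frac{\nu_i(b|a)}{\nu_i(b|-)}\ge\frac{\nu_i(-|a)}{\nu_i(-|-)}\ge\frac{\nu_i(-|+)}{\nu_i(-|-)}=q(L_i,R_i)\ge q.
\end{equation}
Define Markov operators
\[
K_iF(\sigma):=\sum_b\nu_i(b|-)\,\mu\bigl(F\,\big|\,\sigma_{L_i},\ \sigma_{R_i}=b\bigr).
\]
Then $K_0F=\mu(F)$ and $K_mF=F$. By \eqref{eq:doeblin} we have $(K_iF)^2\le K_i(F^2)\le q^{-1}\mu(F^2|\sigma_{L_i})$. Hence $K_i$ has norm at most $q^{-1/2}$ on $L^2(\mu)$.

Let $f$ be increasing and put $f_i:=\mu(f\,|\,\sigma_{L_{i-1}\cup R_i})$. Then $f_i$ is increasing and $\|f-f_i\|_2^2\le\tau\cE(f)$. Both $K_if_i$ and $K_{i-1}f_i$ are averages of $f_i(\sigma_{L_{i-1}},\cdot)$ over the spins in $R_i$. The first average is conditioned on $\sigma_{L_i}\equiv-$ and the second only on $\sigma_{L_{i-1}}\equiv-$. Therefore $K_if_i\le K_{i-1}f_i$, and pointwise
\[
f-\mu(f)=\sum_{i=1}^m(K_i-K_{i-1})f\le\sum_{i=1}^m(K_i-K_{i-1})(f-f_i).
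\]
It follows that $\|(f-\mu(f))_+\|_2^2\le4m^2\tau q^{-1}\cE(f)$. The same bound for the increasing function $-f(-\sigma)$ controls the negative part.

It remains to recall that the spectral gap $\lambda$ has an increasing eigenfunction. Increasing functions span $L^2(\mu)$, so some increasing $g$ has a non-zero projection on the eigenspace. This projection is the limit of the increasing functions $e^{\lambda t}(P_tg-\mu(g))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fast}]
Let $\Omega=[r,nr]^d$ carry couplings $J'\le J$, and let $(S_i)$ be an optimal sweep. Let $L_i$ be the set of $x\in\Omega$ such that all cells $Q_z\ni x$ with $z\in\Gamma$ lie in $S_i$. Define $R_i$ in the same way from $S_i^c$. These sequences are monotone as required by Lemma~\ref{lem:sweep}. Apart from one vertex, $D_i$ is covered by the cells split by $S_{i-1}$ or $S_i$. Thus $|D_i|\le C_\ell n^{d-1}$, and the crude bound gives $\log\tau=o(n^{d-1})$.

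Fix $i$ and $j$. Suppose that, for each cell split by $S_i$, no open path in $Q^j_z$ joins $\partial Q_z^j\cap S_i$ to $\partial Q^j_z\setminus S_i$. We claim that $L_i\nleftrightarrow R_i$. Otherwise, cut an open path from $L_i$ to $R_i$ at its visits to $\bigcup_z\partial Q^j_z$. Some piece, lying in a single cube $Q^j_z$, has exactly one end in $S_i$. The cell $Q_z$ is then split, so it misses $L_i\cup R_i$. Both ends of the piece therefore lie on $\partial Q^j_z$, a contradiction.

Since split cells miss $L_i\cup R_i$, the FKG inequality and monotonicity now give $-\log q(L_i,R_i)\le\sum_{z\in\Gamma}H^j_z(S_i)$. Averaging over $j$ shows that $q(L_i,R_i)\ge e^{-W(\Gamma)}$. The number of steps is polynomial in $n$, and Lemma~\ref{lem:sweep} finishes the proof.
\end{proof}

\subsection{Decoupling by walls}
The energy is defined with wired boundary conditions, under which disconnections are least likely. For Proposition~\ref{prop:slow} we must show that other boundary conditions do not make them much cheaper.

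Let $Q=Q_z^j$. The \emph{depth} of $x\in Q$ is its distance to $\partial Q$. The vertices of depth at most $10\ell$ form the \emph{shell}, and those of depth at least $10\ell$ form a cube $Q^-$. The following lemma is a simple instance of the passage from weak mixing to ratio mixing; cf.\ Alexander~\cite{Alexander}.

\begin{lemma}\label{lem:decouple}
Let $\beta>\beta_c$ and let $\ell$ be large. Then $\phi^\xi_{Q,J^*}(D)\le8\,\phi^{\xi'}_{Q,J^*}(D)$ for all $\xi,\xi'$ and every event $D$ depending on the edges of $Q^-$.
\end{lemma}

\begin{proof}
Let $Z(a,\xi)$ be the total weight of the configurations that equal $a$ on $Q^-$; we consider only $a$ of positive weight. Let $\pi_{a,\xi}$ be the corresponding conditional law of the configuration $\eta$ on the edges whose endpoints have depths in $[3\ell,7\ell]$.

Call $\eta$ \emph{simple} if at most one of its clusters joins depth $3\ell$ to depth $7\ell$. This holds if all vertices of depth $5\ell$ are good. Indeed, these vertices form a connected set, and the distinguished clusters of neighboring good vertices intersect. By \eqref{eq:good}, $\eta$ is simple with $\pi_{a,\xi}$-probability $1-o(1)$ as $\ell\to\infty$.

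Contract the clusters of a simple $\eta$. The remaining edges on the inner side, and those on the outer side together with the wiring $\xi$, then form two graphs with at most one common vertex. The number of clusters is thus a sum of two separate contributions, and so
\begin{equation}\label{eq:factor}
Z(a,\xi)\,\pi_{a,\xi}(\eta)=Z_1(a,\eta)\,Z_2(\eta,\xi)
\end{equation}
for some functions $Z_1,Z_2$.

All the laws $\pi_{a,\xi}$ lie stochastically between a minimal and a maximal one. The number of edges is polynomial in $\ell$, so by \eqref{eq:mixing} any two of these laws are at total-variation distance $o(1)$. Given $a,a'$, there is therefore a simple $\eta$ for which $\pi_{a',\xi}(\eta)$, $\pi_{a,\xi'}(\eta)$ and $\pi_{a',\xi'}(\eta)$ are all within a factor $2$ of $\pi_{a,\xi}(\eta)$. By \eqref{eq:factor},
\[
Z(a,\xi)Z(a',\xi')\le8\,Z(a,\xi')Z(a',\xi).
\]
Sum this over $a\in D$ and over all $a'$.
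\end{proof}

\subsection{Proof of Proposition~\ref{prop:slow}}
Let $P$ and $E$ refer to the Edwards--Sokal measure on $\Gamma^\sharp$, and let $n$ be the side of $\Gamma$.

\STEP{1}{Phases}
The \emph{inner wall} is the set of $x\in\wh\Gamma$ having some coordinate in $[10\ell,w-10\ell)$ modulo $r$. It is a union of \emph{blocks} $y+[0,\ell)^d$ with $y\in\ell\Z^d$, and its intersection with each cell is connected. A block is \emph{bad} if one of its vertices is not good. By \eqref{eq:good} and the domain Markov property, applied to a well-separated subfamily,
\begin{equation}\label{eq:peierls}
P(b\text{ given blocks are all bad})\le e^{-c_1\ell b},
\end{equation}
where $c_1>0$ does not depend on $\ell$.

The \emph{phase} of a good vertex is the spin of its distinguished cluster. Neighboring good vertices have the same phase. Define $S\subset\wh\Gamma$ as follows. A vertex of the inner wall is in $S$ if its block is not bad and has phase $+$. Any other vertex $x$ is in $S$ if and only if $r\lfloor x/r\rfloor+10\ell\mathbf 1$ is. Call $z\in\Gamma$ \emph{defective} if $Q_z$ contains a bad block. Only cells with defective $z$ can be split by $S$.

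\STEP{2}{Removing small contours}
A \emph{contour} is an $\ell^\infty$-connected component of the defective points. It is \emph{large} if it has at least $\log n$ points, and \emph{small} otherwise. Its \emph{box} is the smallest rectangular box containing its cells. Let $\cZ$ be the union of the large contours.

For a contour $\gamma$, consider the edges between $S$ and $\wh\Gamma\setminus S$ that lie in a cell of $\gamma$. Every unit square of $\wh\Gamma$ lies in some cell, and hence contains an even number of these edges. They therefore form the edge boundary in $\wh\Gamma$ of a set $S_\gamma$. If $\gamma$ is small, the complement of its box is connected, and we choose $S_\gamma$ inside the box. Let $S'$ be the symmetric difference of $S$ and all $S_\gamma$ with $\gamma$ small. By symmetry of $H_z$,
\begin{equation}\label{eq:Sprime}
H_\Gamma(S')=\sum_{z\in\cZ}H_z(S).
\end{equation}

\STEP{3}{The cost of large contours}
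The \emph{pattern} of a configuration consists of $\cZ$, the bad blocks in the cells of $\cZ$, and the restriction of $S$ to these cells. Fix a pattern with $b$ bad blocks, and let $\mathsf E$ be the value of \eqref{eq:Sprime}. Note that $|\cZ|\le2^db$. We claim that
\begin{equation}\label{eq:pattern}
P(\text{pattern})\le e^{-\mathsf E+Cb}.
\end{equation}

Fix $j$, take $z\in\cZ$ and write $Q=Q^j_z$. For $x$ in the shell of $Q$, the cube $\Lambda_\ell(x)$ lies in $Q_z$ and in the inner wall. Call $x$ \emph{safe} if $\Lambda_\ell(x)$ meets no bad block of the pattern. Let $D_z$ be the event that no open path in $Q^-$ joins a safe vertex of $\partial Q^-\cap S$ to a safe vertex of $\partial Q^-\setminus S$, with $S$ as prescribed by the pattern.

If the pattern occurs, then so does $D_z$. Indeed, safe vertices of opposite phases are more than $\ell$ apart, so an open path between them would join two distinguished clusters with opposite spins. By Lemma~\ref{lem:decouple} and successive conditioning,
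\[
P(\text{pattern})\le\prod_{z\in\cZ}8\,\phi^1_{Q^j_z,J^*}(D_z).
\]

Now suppose that $D_z$ occurs and that all edges at unsafe shell vertices are closed. Along any open path in $Q$, consecutive visits to the shell are at safe vertices. These are either neighbors or joined inside $Q^-$, so they lie on the same side of $S$. Hence $\partial Q\cap S\nleftrightarrow\partial Q\setminus S$. Let $b_{z,j}$ count the bad blocks within distance $\ell$ of the shell. The FKG inequality gives
\[
\phi^1_{Q^j_z,J^*}(D_z)\le\exp\bigl\{-H_z^j(S)+C\ell^db_{z,j}\bigr\}.
\]
A block is counted for at most $d$ values of $j$, one for each coordinate, and for at most $2^d$ values of $z$. Thus $\sum_{z,j}b_{z,j}\le Cb$. Taking the geometric mean of the resulting bounds over the $\ell^d$ values of $j$ proves \eqref{eq:pattern}.

\STEP{4}{Summing over patterns}
There are at most $n^dC^u\le(e^dC)^u$ possible large contours with $u$ points. So there are at most $C^b$ choices of $\cZ$ with $|\cZ|\le2^db$, and then at most $(Cr^d)^b$ choices of the bad blocks. Within a cell, each bad block creates at most $2d$ components of the remaining blocks. This leaves at most $C^b$ choices for $S$. In total, at most $\ell^{Cb}$ patterns have $b$ bad blocks.

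Put $W_*:=(1-\epsilon)W(\Gamma)$. We combine \eqref{eq:peierls} and \eqref{eq:pattern} with exponents $\epsilon$ and $1-\epsilon$. For $\ell$ large, this gives
\begin{equation}\label{eq:tail}
P\bigl(H_\Gamma(S')\ge W_*\bigr)\le e^{-(1-\epsilon)W_*}\sum_{b\ge1}\ell^{Cb}e^{-\epsilon c_1\ell b}\le e^{-(1-2\epsilon)W(\Gamma)}.
\end{equation}

\STEP{5}{A test function}
Realize the coupling as $\omega_{xy}=\zeta_{xy}1_{\{\sigma_x=\sigma_y\}}$, where the $\zeta_e$ are independent Bernoulli variables, independent of $\sigma$. For fixed $\zeta$, reversing $\sigma_x$ changes the bad blocks and $S$ only within distance $2r$ of $x$. It affects boundedly many contours, so it changes $S'$ in at most $h:=C_\ell(\log n)^d$ vertices.

Call a set \emph{reachable} if it ends a sequence that starts at $\emptyset$, has all energies below $W_*$, and changes at most $h$ vertices at each step. For large $n$, Lemma~\ref{lem:jump} and \eqref{eq:Wbounds} show that $\wh\Gamma$ is not reachable. Let $F(\sigma,\zeta):=-1$ if $S'$ is reachable and $F:=1$ otherwise.

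If one spin flip changes $F$, then $H_\Gamma(S')\ge W_*$ before or after the flip. Let $P_t$ act on $\sigma$ with $\zeta$ fixed. By the spectral theorem and \eqref{eq:tail}, for $t\le e^{(1-3\epsilon)W(\Gamma)}$,
\begin{equation}\label{eq:frozen}
E\bigl[(F-P_{t/2}F)^2\bigr]\le t\,E\,\cE\bigl(F(\cdot,\zeta)\bigr)\le C|\Gamma^\sharp|\,e^{-\epsilon W(\Gamma)}\ \underset{n\to\infty}\longrightarrow\ 0.
\end{equation}

\STEP{6}{Overlap with the spins}
Fix $z_0\in\Gamma$, and put $x_0:=rz_0+10\ell\mathbf 1$ and $\Sigma:=\sum_{y\in\Lambda_\ell(x_0)}\sigma_y$. Let $G$ be the event that all contours are small and none of their boxes contains $x_0$. It depends only on $\omega$.

Among any $u$ cells, at least $2^{-d}u$ are disjoint. By \eqref{eq:peierls}, $u$ given points are thus all defective with probability at most $e^{-c\ell u}$. At most $C^u$ possible contours of size $u$ violate $G$, so $P(G^c)\le Ce^{-c\ell}$.

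On $G$ we have $S'\in\{\emptyset,\wh\Gamma\}$, and $F$ is the phase of $x_0$. There $E(\Sigma F|\omega)$ counts the vertices of $\Lambda_\ell(x_0)$ connected to the distinguished cluster, so it is at least $1$. For $\ell$ large we get $E(\Sigma F)\ge P(G)-|\Lambda_\ell|P(G^c)\ge\frac12$. By \eqref{eq:frozen}, for large $n$,
\[
\|P_{t/2}\Sigma\|_2\ge E(F\,P_{t/2}\Sigma)=E(\Sigma\,P_{t/2}F)\ge\tfrac14.
\]
Hence some $y$ has $\mu_{\Gamma^\sharp}(\sigma_yP_t\sigma_y)=\|P_{t/2}\sigma_y\|_2^2\ge(4|\Lambda_\ell|)^{-2}$.\qed

\section{Dilating the Environment}\label{sec:dilate}

We now show that a high barrier can be reproduced on any larger scale, at the same cost per unit volume. In this section $\ell$ is fixed and constants may depend on it. Write
\[
\Gamma:=[0,n)^d,\qquad\Gamma_M:=[-Mn,2Mn)^d.
\]

\begin{theorem}[Dilation]\label{thm:dilate}
For every $\epsilon>0$ there is $n_0$ such that, for all $n\ge n_0$, all integers $M\ge1$ and all $W_0>0$,
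\[
\PP\bigl(W(\Gamma_M)\ge M^{d-1}(W_0-\epsilon n^{d-1})\bigr)\ge e^{-\epsilon(Mn)^d}\,\PP\bigl(W(\Gamma)\ge W_0\bigr)^{M^d}.
\]
\end{theorem}

The idea is that a high barrier is certified by a bounded number of flows with small divergence. On a suitable scale, all these flows are nearly constant on average. Pieces of the environment can then be repeated together with their flows.

\subsection{Flows}
Extend $H_z$ to real functions by $H_z(f):=\int_\R H_z(\{f>s\})\,ds$. Let
\[
\cP_z:=\Bigl\{g\in\R^{Q_0}\colon\sum_{x\in Q_0}g(x)=0,\quad\sum_{x\in S}g(x)\le H_z(rz+S)\text{ for all }S\subset Q_0\Bigr\}.
\]
Since $H_z$ is submodular, the theorem of Edmonds and Lov\'asz~\cite{Lovasz} states that
\begin{equation}\label{eq:lovasz}
H_z(f)=\max_{g\in\cP_z}\ \sum_{x\in Q_0}g(x)f(rz+x).
\end{equation}
The polytope $\cP_z$ contains $0$ and increases with $J$. It is contained in the bounded polytope $\cP^*$ obtained for $J\equiv1$.

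A \emph{flow} is a finitely supported family $g=(g_z)_{z\in\Z^d}$ of vectors in $\R^{Q_0}$, each with sum zero. Its divergence is
\[
\Div g(x):=\sum_{z\colon x\in Q_z}g_z(x-rz).
\]
The flow is \emph{admissible} on a cube $\Gamma'$ if it vanishes outside $\Gamma'$ and $g_z\in\cP_z$ for all $z$. By \eqref{eq:lovasz}, $H_{\Gamma'}(f)$ is the maximum of $\langle\Div g,f\rangle$ over admissible flows.

For a function $U$ of the cell index, write $U^\uparrow(x):=U(\lfloor x/r\rfloor)$ and $\nabla_iU(z):=U(z+e_i)-U(z)$. We have
\[
\langle\Div g,U^\uparrow\rangle=\sum_z\sum_{x\in Q_0}g_z(x)\bigl[U(z+\lfloor x/r\rfloor)-U(z)\bigr].
\]
Telescoping each difference along a fixed monotone path gives
\[
\langle\Div g,U^\uparrow\rangle=\sum_zv[g](z)\cdot\nabla U(z),
\]
where $v[g](z)\in\R^d$ is a fixed linear function of $(g_{z-y})_{y\in\{0,1\}^d}$.

Let $\mathsf a_\rho$ denote averaging in the cell index over $\Lambda_\rho(z)$. It commutes with $g\mapsto v[g]$ and does not increase $\|\Div g\|_\infty$. It maps bounded functions to $(C/\rho)$-Lipschitz ones. We will use the following discrete form of the div--curl lemma~\cite{Murat}.

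\begin{lemma}\label{lem:divcurl}
Let $U$ be defined on a cube containing the $(\rho+3)$-neighborhood of the support of a flow $g$. Then
\[
\Bigl|\langle\Div g,U^\uparrow\rangle-\sum_z\mathsf a_\rho v[g](z)\cdot\nabla U(z)\Bigr|\le C\rho\,\|\Div g\|_\infty\|\nabla U\|_1.
\]
\end{lemma}

\begin{proof}
The sum equals $\langle\Div g,(\mathsf a_\rho U)^\uparrow\rangle$. On the support of $\Div g$, the function $(U-\mathsf a_\rho U)^\uparrow$ has $\ell^1$-norm at most $C\rho\|\nabla U\|_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dilate}}
We may assume that $\PP(W(\Gamma)\ge W_0)>0$. Let $\delta$ be small, with $1/\delta$ an integer. We will choose $m$, $j_0$ and $\rho_0$ depending on $\delta$, and then take $n$ large. The constants $C$ depend on none of these, nor on $M$.

\STEP{1}{Finitely many flows}
Put $\lambda:=1/(\delta n)$. For $U\colon\Gamma_1\to[0,1]$ define
\[
H^\lambda(U):=\min_{f\colon\wh\Gamma\to\R}\bigl\{H_\Gamma(f)+\lambda\|f-U^\uparrow\|_{\ell^1(\wh\Gamma)}\bigr\}.
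\]
By the minimax theorem, $H^\lambda(U)$ is the maximum of $\langle\Div g,U^\uparrow\rangle$ over flows admissible on $\Gamma$ with $\|\Div g\|_\infty\le\lambda$.

By \eqref{eq:Wbounds}, there is $C_1$ such that always $dW(\Gamma_M)\le C_1(Mn)^{d-1}$. Let $\mathcal U$ be the set of $U\colon\Gamma_1\to[0,1]$ with $\|\nabla U\|_1\le C_1n^{d-1}$. It has a $\delta^2n^d$-net $U^1,\dots,U^m$ in $\ell^1$, with $m$ independent of $n$. To see this, average over boxes of side about $c\delta^2n$, apply the Poincar\'e inequality, and round the values. For each environment, choose a maximizing flow $g^i$ for $H^\lambda(U^i)$. Then
\begin{equation}\label{eq:net}
H^\lambda(U)\le\max_{i\le m}\,\langle\Div g^i,U^\uparrow\rangle+C\delta n^{d-1},\qquad U\in\mathcal U.
\end{equation}

\STEP{2}{Choosing a scale}
Write $v^i:=v[g^i]$ and $\rho_j:=\rho_0\delta^{-3j}$. The Fourier symbol of $\mathsf a_\rho$ at $\xi\in[-\pi,\pi]^d$ is $1+O(\rho|\xi|)$, and its modulus is at most $\min\{1,C/(\rho|\xi|)\}$. By Plancherel's identity,
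\[
\sum_{j\ge0}\|\mathsf a_{\rho_j}v^i-\mathsf a_{\rho_{j+1}}v^i\|_2^2\le C\|v^i\|^2_2\le Cn^d.
\]
So for some $j<j_0$, the sum over $i$ of the $j$-th terms is at most $Cmn^d/j_0$. Put
\[
\rho:=\rho_j,\qquad R:=\rho/\delta^2,\qquad\rho':=\rho/\delta^3,\qquad V^i:=\mathsf a_{\rho'}v^i.
\]
We take $n$ so large that $\lambda\rho'\le\delta$ for every possible $j$.

Partition $\Z^d$ into \emph{tiles} $Ry+[0,R)^d$. A tile $B$ is \emph{regular} if $B\subset\Gamma$ and $|\mathsf a_\rho v^i-V^i|\le\delta$ on $B$ for all $i$. If such a difference exceeds $\delta$ at one point of a tile, then by the Lipschitz bound it exceeds $\delta/2$ at $(c\delta\rho)^d$ points of that tile. For $j_0$ large, the irregular tiles inside $\Gamma$ therefore have total volume at most $\delta n^d$. For each regular $B$ and each $i$, choose $V^i_B\in\delta\Z^d$ with $|V^i-V^i_B|\le C\delta$ on $B$. This is possible because $R/\rho'=\delta$.

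The \emph{type} of the environment consists of $\rho$, the set of regular tiles and the vectors $V^i_B$. There are at most $j_0(C/\delta)^{dm(n/\rho_0)^d}$ types, which is at most $e^{\delta n^d}$ for $\rho_0$ and $n$ large. Fix a type that is most likely given $W(\Gamma)\ge W_0$.

\STEP{3}{Local events}
For each tile $B$, fix a cutoff $\psi_B\colon\Z^d\to[0,1]$, the same for all tiles up to translation. It vanishes within distance $\delta R$ of $B^c$, equals $1$ at distance at least $2\delta R$ from $B^c$, and is $(\delta/\rho)$-Lipschitz. For regular $B$, let $\cA_B$ be the event that for each $i$ there is a flow $h$ with
\[
h_z\in\psi_B(z)\cP_z\ \text{ for all }z,\qquad\|\Div h\|_\infty\le C_2\delta/\rho,\qquad\|\mathsf a_\rho v[h]-\psi_BV^i_B\|_\infty\le C_2\delta.
\]
If $C_2$ is a large enough constant, then every environment of the chosen type lies in $\cA_B$, as shown by $h=\psi_Bg^i$. The events $\cA_B$ are increasing and depend on disjoint sets of edges. Hence
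\begin{equation}\label{eq:product}
\prod_{B\text{ regular}}\PP(\cA_B)\ge e^{-\delta n^d}\,\PP\bigl(W(\Gamma)\ge W_0\bigr).
\end{equation}
Now fix one environment $J^0$ of the chosen type with $W(\Gamma)\ge W_0$. From here on, $g^i$, $V^i$, $H_\Gamma$ and $H^\lambda$ refer to $J^0$.

\STEP{4}{The dilated environment}
For a regular tile $B$, the set $\{z\colon\lfloor z/M\rfloor\in B\}$ is a union of $M^d$ tiles, which we call the \emph{copies} of $B$. Let $\psi$ be the sum of the cutoffs of all copies of all regular tiles. Put
\[
\Pi:=\bigl\{z\colon\psi(z)<1,\ \lfloor z/M\rfloor\in\Gamma+\Lambda_{\rho'}\bigr\},
\]
so that $|\Pi|\le C\delta(Mn)^d$. Let $\cA$ be the event that the translate of $\cA_B$ occurs in every copy of every regular $B$, and that $J\equiv1$ in $Q_z$ for all $z\in\Pi$. By Harris' inequality and \eqref{eq:product},
\begin{equation}\label{eq:probA}
\PP(\cA)\ge e^{-C\delta(Mn)^d}\,\PP\bigl(W(\Gamma)\ge W_0\bigr)^{M^d}.
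\end{equation}

Take $J\in\cA$ and $i\le m$. Let $h$ be the sum over all copies of the $i$-th flows supplied by the local events. Put $\bar g:=\mathsf a_{\rho'}g^i$, which takes values in $\cP^*$ and has $v[\bar g]=V^i$. Define
\[
g'_z:=h_z+(1-\psi(z))\,\bar g_{\lfloor z/M\rfloor}.
\]
The second term vanishes outside $\Pi$, and $\cP_z=\cP^*$ on $\Pi$. By convexity, $g'$ is admissible on $\Gamma_M$ for $J$.

For any $z$ and $y$, the vectors $\bar g_{\lfloor(z+y)/M\rfloor}$ and $\bar g_{\lfloor z/M\rfloor+y}$ differ by at most $C|y|/\rho'$. Also $\|\Div\bar g\|_\infty\le\lambda$, the cutoff $\psi$ is $(\delta/\rho)$-Lipschitz, and the flows in different copies are supported more than $2\rho/\delta$ apart. Consequently,
\begin{equation}\label{eq:gprime}
\|\Div g'\|_\infty\le C\delta/\rho,\qquad\sup_z\bigl|\mathsf a_\rho v[g'](z)-V^i(\lfloor z/M\rfloor)\bigr|\le C\delta.
\end{equation}

\STEP{5}{Scaling a sweep down}
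Let $W':=W(\Gamma_M)$, computed for $J$, and let $S$ be a term of an optimal sweep. Put $u(z):=1_S(rz)$ for $z\in\Gamma_M$. At most $W'$ cells are split by $S$. Hence $\|\nabla u\|_1\le dW'$, and $u^\uparrow$ differs from $1_S$ in at most $CW'$ vertices. By admissibility, Lemma~\ref{lem:divcurl} and \eqref{eq:gprime},
\[
W'\ge\langle\Div g',1_S\rangle\ge\sum_zV^i(\lfloor z/M\rfloor)\cdot\nabla u(z)-C\delta W'.
\]
For $z\in\Gamma_1$, let $U(z)$ be the average of $u$ over $Mz+[0,M)^d$. Then
\[
M^d\,\nabla_kU(z)=\sum_{y\in Mz+[0,M)^d}\ \sum_{s=0}^{M-1}\nabla_ku(y+se_k).
\]
Thus $\|\nabla U\|_1\le M^{1-d}\|\nabla u\|_1$, so $U\in\mathcal U$. The same identity and the Lipschitz bound on $V^i$ give
\[
\Bigl|M^{d-1}\sum_zV^i(z)\cdot\nabla U(z)-\sum_zV^i(\lfloor z/M\rfloor)\cdot\nabla u(z)\Bigr|\le CW'/\rho'.
\]
Now apply Lemma~\ref{lem:divcurl} to $g^i$ on scale $\rho'$, recalling that $\lambda\rho'\le\delta$. This yields $\langle\Div g^i,U^\uparrow\rangle\le M^{1-d}W'+C\delta n^{d-1}$ for every $i$. By \eqref{eq:net},
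\begin{equation}\label{eq:relaxed}
H^\lambda(U)\le M^{1-d}W'+C\delta n^{d-1}\le Cn^{d-1}.
\end{equation}

\STEP{6}{Rounding}
Let $Y:=\{U^\uparrow>\frac12\}\cap\wh\Gamma$. The $\ell^1$-Poincar\'e inequality in cubes of side $M$ gives
\[
\sum_zU(z)(1-U(z))\le CM^{1-d}\|\nabla u\|_1\le Cn^{d-1}.
\]
Let $f$ attain the minimum in $H^\lambda(U)$. By \eqref{eq:relaxed} and the last display, $\|f-1_Y\|_1\le C\delta n^d$. By the definition of $H_\Gamma(f)$, some level set $X=\{f>s\}$ with $s\in[\sqrt\delta,1-\sqrt\delta]$ satisfies
\[
H_\Gamma(X)\le M^{1-d}W'+C\sqrt\delta\,n^{d-1},\qquad|X\triangle Y|\le C\sqrt\delta\,n^d.
\]
As $S$ runs through the sweep, $Y$ goes from $\emptyset$ to $\wh\Gamma$ in steps of at most $r^d$ vertices. The sets $X$, with $\emptyset$ and $\wh\Gamma$ added at the ends, thus satisfy the assumption of Lemma~\ref{lem:jump} with jumps of size $C\sqrt\delta\,n^d$. That lemma, applied to $J^0$, gives
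\[
W_0\le M^{1-d}W'+C\delta^{1/(2\alpha)}n^{d-1}.
\]
This holds for every $J\in\cA$. Together with \eqref{eq:probA}, it proves the theorem for $\delta$ small.\qed

\section{Proof of Main Theorems}\label{sec:main}

From now on, $\beta>\beta_c$ and \eqref{P} holds. We take \eqref{eq:A} as the definition of $A$. The remaining ingredient is that slow relaxation can always be attributed to a single cube of the right size.

\subsection{Localization}
Let $\cC_x$ be the open cluster of $x$ and put
\[
\theta_x(V):=\phi^1_{\Lambda_{2V}(x),J}\bigl(|\cC_x|\ge V\bigr).
\]

\begin{lemma}\label{lem:tails}
We have $\E\,\theta_x(V)\le Ce^{-cV}$.
\end{lemma}

\begin{proof}
A union bound over $\partial\Lambda_s$ shows that
\[
\eta:=\E\,\phi^1_{\Lambda_{2s},J}(\Lambda_s\leftrightarrow\partial\Lambda_{2s})\le|\partial\Lambda_s|\,\E\,\mu^+_{\Lambda_{s-1}}(\sigma_0).
\]
By \eqref{P}, we can fix $s$ with $\eta$ as small as we wish. Suppose that $|\cC_x|\ge V>|\Lambda_{2s}|$. Then there is a connected set of $u=\lceil cV\rceil$ points $y\in s\Z^d$, containing a given point near $x$, such that $\Lambda_{2s}(y)\subset\Lambda_{2V}(x)$ and $\Lambda_s(y)\leftrightarrow\partial\Lambda_{2s}(y)$. There are at most $C_d^u$ such sets, and each contains $5^{-d}u$ points whose cubes $\Lambda_{2s}(y)$ are disjoint. Monotonicity in the boundary condition and independence of the couplings give $\E\,\theta_x(V)\le C_d^u\eta^{5^{-d}u}$.
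\end{proof}

\begin{lemma}[Weak Poincar\'e inequality]\label{lem:weak}
Consider $\mu^+_\Delta$ on a finite set $\Delta$, with couplings $J'\le J$. Let $V,N\ge1$ be integers, and let $T_*$ be the maximum of $T(B)$ over the cubes $B$ of side $N$ that meet $\Delta$. Then
\[
\Var f\le C|\Delta|^C\Bigl(Ne^{CV/N}\,T_*\,\cE(f)+\|f\|_\infty^2\sum_{x\in\Delta}\theta_x(V)\Bigr).
\]
\end{lemma}

\begin{proof}
Contract $\Delta^c$ to one vertex $\gh$, and write $G_x:=(f(\sigma^{\cC_x})-f(\sigma))^2\,1_{\{\gh\notin\cC_x\}}$. Apply \eqref{eq:SW} to the even function $f(\sigma_\gh\sigma)$, and then the Efron--Stein inequality to the cluster spins. This gives
\[
\Var f\le C|\Delta|^C\sum_xE\,G_x.
\]
Given the cluster of $\gh$, the rest is a free random-cluster model. So $E(G_x;|\cC_x|\ge V)\le4\|f\|_\infty^2\theta_x(V)$.

Next, let $B$ be a cube of side $N$ and $y\in B\cap\Delta$. Let $B'$ be the set of vertices of $B\cap\Delta$ connected neither to $\gh$ nor to $\Delta\setminus B$. Condition on $B'$ and on the configuration outside it. If $y\in B'$, then both $\sigma$ and $\sigma^{\cC_y}$ have law $\mu_{B'}$ on $B'$. The conditional mean of $G_y$ is then at most four times the conditional variance of $f$. Applying the Poincar\'e inequality in $B'$ and averaging, we obtain
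\begin{equation}\label{eq:intile}
E(G_y;\,\cC_y\subset B)\le CT_*\,\cE(f).
\end{equation}

It remains to reduce the case $|\cC_x|<V$, $\gh\notin\cC_x$ to \eqref{eq:intile}. Consider the $N$ diagonal shifts of a tiling by cubes of side $N$. Each edge joins two different tiles for exactly one shift. So for some shift, at most $2dV/N$ such edges meet $\cC_x$. Close them and call the result $\omega'$.

The weight of $(\sigma,\omega)$ is at most $e^{CV/N}$ times that of $(\sigma,\omega')$. Given the shift and $\omega'$, there are at most $2^{2dV/N}$ possible $\omega$. Indeed, $\omega$ is recovered by exploring from $x$, with one binary choice for each edge between tiles that is met. The set $\cC_x$ is a union of at most $|\Delta|$ clusters of $\omega'$, each inside a tile. Reverse them one at a time. For fixed $\omega'$, each reversal is a weight-preserving bijection of the spin configurations. By the Cauchy--Schwarz inequality,
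\[
E(G_x;\,|\cC_x|<V)\le e^{CV/N}|\Delta|\sum_{\text{shifts}}\ \sum_{y\in\Delta}E(G_y;\,\cC_y\text{ lies in one tile}).
\]
Now \eqref{eq:intile} completes the proof.
\end{proof}

For $x\in\Omega\subset\Z^d$, with $\Omega$ finite or not, consider the dynamics in $\Omega$ with free boundary condition, started from all plus. Let $m_x(t)$ be the supremum over $\Omega$ of the expected spin at $x$ at time $t$. To exploit Lemma~\ref{lem:weak}, we release the spins one at a time. This device appears in El Alaoui, Eldan, Gheissari and Piana~\cite{EEGP}.

\begin{lemma}\label{lem:local}
Let $2\le N\le V$, and let $T_*$ be the maximum of $T(B)$ over the cubes of side $N$ that meet $\Lambda_{2V}$. Then
\[
m_0(t)\le V^C\exp\Bigl\{-\frac t{V^Ce^{CV/N}T_*}\Bigr\}+V^C\sum_{x\in\Lambda_{2V}}\theta_x(V)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $\Omega\ni0$ and set the couplings of all edges not contained in $\Omega$ to zero. Enumerate $\Delta:=\Omega\cap\Lambda_{2V-1}$, and let $\Delta_i$ consist of its first $i$ vertices. Divide $[0,t]$ into $|\Delta|$ equal stages. During stage $i$, update only the spins in $\Delta_i$ and keep the others equal to $+$. Under the monotone coupling, this process dominates the original one.

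The density $f$ of $\mu^+_{\Delta_{i-1}}$ with respect to $\mu^+_{\Delta_i}$ is bounded by $C$. So is $f_s:=P_sf$, for the dynamics of stage $i$. By Lemma~\ref{lem:weak}, $\Var f_s\le\tau\cE(f_s)+\vartheta$, where $\tau=V^Ce^{CV/N}T_*$ and $\vartheta=V^C\sum_{x\in\Lambda_{2V}}\theta_x(V)$. Since $\frac d{ds}\Var f_s=-2\cE(f_s)$, we get
\[
\Var f_s\le Ce^{-2s/\tau}+\vartheta.
\]
The square root of this bounds the total-variation error of one stage. Summing over the stages bounds the distance from the final law to $\mu^+_\Delta$. Finally, $\mu^+_\Delta(\sigma_0)\le\theta_0(V)$.
\end{proof}

\subsection{Key propositions}
We first check that $A<\infty$. Fix $\ell$ as in Proposition~\ref{prop:slow} with $\epsilon=\frac16$. An autocorrelation of at least $c_\ell$ at time $t$ forces $\trel\ge c'_\ell t$. By \eqref{eq:Wbounds}, there is thus $a>0$ such that every large undiluted cube of side $N$ has $\log T\ge aN^{d-1}$. For this $a$ we have $I(a)\le d\log(1/p)$.

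\begin{proposition}[Lower bound]\label{prop:lower}
Let $\epsilon>0$. For all large real $k$, there are a cube $\Lambda$ of side at most $C_\epsilon k^{1/(d-1)}$ and an event of probability at least $e^{-(A+\epsilon)k^\alpha}$, depending on the edges that meet $\Lambda$, on which $J=0$ on all edges leaving $\Lambda$ and
\[
\max_{y\in\Lambda}\ \mu_\Lambda(\sigma_yP_{e^k}\sigma_y)\ge c_\epsilon.
\]
\end{proposition}

\begin{proof}
Choose $a$ with $a^{-\alpha}I(a)<A+\epsilon/2$, and let $\eta>0$ be small. Fix $\ell\ge1/\eta$ so that Proposition~\ref{prop:slow} holds with $\eta$ in place of $\epsilon$. By the definition of $I(a)$ and Proposition~\ref{prop:fast}, there are arbitrarily large $N$ such that, with $n:=\lceil N/r\rceil+1$,
\[
\PP\bigl(W([0,n)^d)\ge(a-\eta)N^{d-1}\bigr)\ge e^{-(I(a)+\eta)N^d}.
\]
Fix one such large $N$. Since $n\le N$, Theorem~\ref{thm:dilate} gives, for every $M\ge1$,
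\[
\PP\bigl(W(\Gamma_M)\ge(a-2\eta)(MN)^{d-1}\bigr)\ge e^{-(I(a)+2\eta)(MN)^d}.
\]
The cube $\Lambda:=\Gamma_M^\sharp$ has side at most $4MN$. Require also that $J=1$ on the wall edges inside $\Lambda$ and $J=0$ on the edges leaving it. This requirement is independent of $W(\Gamma_M)$, and has probability at least $e^{-C\eta(MN)^d}$ for large $M$.

Given $k$, take the least $M$ with $(1-3\eta)(a-2\eta)(MN)^{d-1}\ge k$. Proposition~\ref{prop:slow} gives the bound on the autocorrelation. The event constructed has probability at least
\[
\exp\Bigl\{-\frac{I(a)+C\eta+o(1)}{(1-3\eta)^\alpha(a-2\eta)^\alpha}\,k^\alpha\Bigr\},
\]
which suffices for $\eta$ small.
\end{proof}

\begin{proposition}[Upper bound]\label{prop:upper}
Let $\epsilon>0$ and $K<\infty$. For all large $k$,
\[
\PP\bigl(m_0(e^k)>e^{-Kk^\alpha}\bigr)\le e^{-(A-\epsilon)k^\alpha}.
\]
\end{proposition}

\begin{proof}
We use Lemma~\ref{lem:local} with $V:=\lceil K'k^\alpha\rceil$ and $N:=\lceil(k/a)^{1/(d-1)}\rceil$. Choose $K'$ large. By Lemma~\ref{lem:tails} and Markov's inequality, the second term is then at most $\frac12e^{-Kk^\alpha}$, except with probability $e^{-(A+1)k^\alpha}$.

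Given a small $\eta>0$, choose $a$ so small that $CV/N\le\eta k$ for large $k$. If $\log T_*\le(1-2\eta)k$, then the first term is at most $V^C\exp(-e^{\eta k/2})$. Finally, a union bound and \eqref{eq:A} give
\begin{align*}
\PP\bigl(\log T_*>(1-2\eta)k\bigr)&\le V^C\,\PP\bigl(\log T([1,N]^d)\ge(1-3\eta)aN^{d-1}\bigr)\\
&\le\exp\bigl\{-\bigl((1-3\eta)^\alpha A-o(1)\bigr)k^\alpha\bigr\}.
\end{align*}
The claim follows for $\eta$ small.
\end{proof}

\subsection{Proofs of the limits}

\begin{proof}[Proof of Theorems~\ref{thm:auto} and~\ref{thm:value}]
Monotonicity gives $\mathsf C(t)\le\mathsf M(t)\le\E\,m_0(t)$. By Proposition~\ref{prop:upper} with $K=A+1$,
\[
\mathsf M(e^k)\le2e^{-(A-\epsilon)k^\alpha}.
\]
On the event of Proposition~\ref{prop:lower}, the spins in $\Lambda$ evolve independently of all others. Autocorrelations are non-negative, so translation invariance gives
\begin{equation}\label{eq:Clower}
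\mathsf C(e^k)=\frac1{|\Lambda|}\sum_{y\in\Lambda}\E\,\mu(\sigma_yP_{e^k}\sigma_y)\ge\frac{c_\epsilon}{|\Lambda|}\,e^{-(A+\epsilon)k^\alpha}.
\end{equation}
Both limits therefore exist and equal $-A$.

It remains to show that $A>0$. Apply Lemma~\ref{lem:local} with $V=\lceil c_0k^\alpha\rceil$ and $N=\lceil V^{1/d}\rceil$. By the crude bound, $V^Ce^{CV/N}T_*\le e^{k/2}$ if $c_0$ is small. Lemma~\ref{lem:tails} then gives $\E\,m_0(e^k)\le e^{-ck^\alpha}$. Comparing with \eqref{eq:Clower}, we get $A\ge c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Since $\trel\le C\tmix$, it suffices to bound $\tmix$ from above and $\trel$ from below. Let $\epsilon>0$ be small.

First define $k$ by $(A-\epsilon)k^\alpha=(d+\epsilon)\log L$. Apply Proposition~\ref{prop:upper} with $K=2A$, a union bound and the Borel--Cantelli lemma. Almost surely, for all large $L$ that are powers of two, $m_x(e^k)\le L^{-2d}$ for every $x\in\Lambda_L$. For any $\Omega\subset\Lambda_L$, the monotone coupling of the dynamics in $\Omega$ from all initial states then fails to coalesce by time $e^k$ with probability at most $\sum_{x\in\Omega}m_x(e^k)\le\frac14$. Thus $\tmix(\Lambda_{L'})\le e^k$ for all $L'\in[L/2,L]$.

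Next define $k$ by $(A+\epsilon)k^\alpha=(d-\epsilon)\log L$. The cube $\Lambda_L$ contains $L^{d-o(1)}$ translates of the cube of Proposition~\ref{prop:lower} such that no edge meets two of them. The corresponding events are independent, and each has probability at least $L^{-d+\epsilon}$. So almost surely, for all large $L$, one of them occurs. In that case $\exp\{-e^k/\trel(\Lambda_L)\}\ge c_\epsilon$, that is, $\log\trel(\Lambda_L)\ge k-C_\epsilon$. Letting $\epsilon\downarrow0$ completes the proof.
\end{proof}

\end{document}
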